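\documentclass[reqno]{amsart}

\usepackage{hyperref}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}

\numberwithin{thm}{section}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{int}
\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb R}

\title[Collapsing with arbitrary singularities]{Collapsing to Alexandrov spaces with arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be an arbitrary compact Alexandrov space, and let $M_j$ be $n$-dimensional Riemannian manifolds or Alexandrov spaces converging to $X$ under a lower curvature bound.
We prove that for each large $j$ there is a continuous approximation $M_j\to X$ along which every isotopy of $X$ preserving the extremal subsets lifts to an isotopy of $M_j$ with arbitrarily small error.
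This map is unique up to homeomorphisms of $M_j$ and uniform limits.
It has the approximate lifting property for stratum-preserving homotopies.
The part of $M_j$ over a conical neighborhood of a point in a $k$-dimensional stratum is homeomorphic to the product of $\R^k$ and a fiber depending only on the stratum.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:int}

When a space $M$ collapses to an Alexandrov space $X$ under a lower curvature bound, one expects $M$ to be a singular fibration over $X$.
The fibers should change only across the \textit{extremal stratification} of Perelman--Petrunin \cite{PP}, the decomposition of $X$ into topological manifolds determined by its extremal subsets.
See the introductions of \cite{F:iso} and \cite{F:good} for this problem.

Fibration maps have been constructed under restrictions on $X$ or on the dimension.
Yamaguchi \cite{Y:col} obtained a fiber bundle when $M$ and $X$ are Riemannian manifolds.
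Fujioka \cite{F:fibr} and Jiang--Yao \cite{JY} extended this to Alexandrov spaces when every point of $X$ is strained, and Fujioka \cite{F:iso} allowed finitely many weakly strained points.
Perelman \cite{Per:col} proved a weak homotopy lifting property when $X$ has no proper extremal subsets.
There are no singular fibers in any of these cases.
Singular fibrations are known in dimensions three and four, and for limits with almost regular boundary (\cite{SY}, \cite{MY}, \cite{Y:4}).
For general $X$, Fujioka \cite{F:good}, \cite{F:eu} showed that the \textit{homotopy type} of the fiber is constant along each stratum (see also a related unpublished result of Petrunin reported in \cite[4.6]{A}).

Here we construct a global singular fibration, in an approximate sense, with no assumption on the singularities of $X$ or $M$ and in all dimensions.
We fix the dimension $n$ of $M$ and the lower curvature bound $\kappa$.
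An isotopy of $X$ is \textit{stratified} if it preserves every extremal subset.
Isotopies start at the identity, and the distance between maps is the uniform one.

\begin{thm}\label{thm:main}
Let $X$ be a compact Alexandrov space.
For any $\varepsilon>0$ there is $\mu>0$ such that the following holds.
If $M$ is an $n$-dimensional Alexandrov space and $\theta:M\to X$ is a $\mu$-approximation, then there is a continuous map $f:M\to X$ with $d(f,\theta)<\varepsilon$ and the following property.
\begin{itemize}
\item[($\ast$)]
For any stratified isotopy $g_s$ of $X$ and any $\eta>0$, there is an isotopy $\hat g_s$ of $M$ such that
\[d(f\circ\hat g_s,\,g_s\circ f)<\eta\qquad(0\le s\le1).\]
The same holds for compact families of isotopies.
If $g$ is compactly supported in an open set $V$, then $\hat g$ can be chosen compactly supported in $f^{-1}(V)$.
\end{itemize}
\end{thm}

Note the order of the quantifiers: $M$ and $f$ are fixed before $g$ and $\eta$.
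In Perelman's theorem, by contrast, the error of a lift is tied to the Gromov--Hausdorff distance.
The structure we obtain is canonical.

\begin{thm}\label{thm:uni}
There is $\delta=\delta(X)>0$ such that if $f,f':M\to X$ both satisfy $(\ast)$ and $d(f,f')<\delta$, then $f'$ is a uniform limit of maps $f\circ H_i$, where $H_i$ are homeomorphisms of $M$.
\end{thm}

The first consequence extends Perelman's homotopy lifting theorem to every limit space.

\begin{cor}\label{cor:hlp}
Let $f$ satisfy $(\ast)$ and let $\Lambda$ be a compact metric space.
Let $h:\Lambda\times[0,1]\to X$ be a homotopy each of whose tracks lies in a single stratum, and let $\hat h_0:\Lambda\to M$ be a continuous map with $f\circ\hat h_0=h_0$.
Then for any $\eta>0$, $\hat h_0$ extends to a homotopy $\hat h$ with $d(f\circ\hat h,h)<\eta$.
\end{cor}

The second shows that the fiber over a stratum determines the local structure of $M$ up to homeomorphism, and not only up to homotopy.
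A \textit{normal chart} at a point of a $k$-dimensional stratum is a neighborhood that is, as a stratified space, the product of $\R^k$ and a cone.
Every point has one (\cite{F:cs}).

\begin{cor}\label{cor:fib}
If $\varepsilon$ and $\mu$ in Theorem \ref{thm:main} are small enough, then to each stratum $E$ of $X$ there corresponds a space $F_E\subset M$ such that
\[f^{-1}(V)\cong\R^{\dim E}\times F_E\]
for every normal chart $V$ at every point of $E$.
Moreover, fix $p\in E$ and a sufficiently small $R>0$.
If $M$ is sufficiently close to $X$, the open ball $B(\hat p,R)$ around a lift of $p$ is homeomorphic to $\R^{\dim E}\times F_E$.
\end{cor}

For the top stratum $F_E$ is the usual regular fiber.
One cannot drop the requirement that extremal subsets be preserved, even when $X$ is a topological manifold.
For example, if a Seifert $3$-manifold collapses to its base orbifold, an isotopy moving a cone point has no approximate lifts, because the exceptional fiber is not locally homotopic to a multiple of the regular one.

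The property $(\ast)$ is a stratified form of the approximate isotopy covering property of Hughes \cite{H:aicp}; see \cite{H:tub} for stratified approximate fibrations.
For maps between manifolds with total space of dimension at least five, the passage from small lifting errors to arbitrarily small ones is due to Chapman \cite{Ch}.
These results are not used below.

The outline of the proof follows Perelman \cite{Per:col} (cf.\ \cite{F:good}, \cite{F:cs}): the set $Z$ of points near which the desired map does not exist is shown to be extremal.
We then extend the map across a generic point of $Z$, so that $Z$ is empty.
The main new ingredient is a gluing theorem for maps satisfying $(\ast)$.
Averaging, as in \cite{F:fibr}, \cite{F:iso}, is not available at singular points.
Nor can we apply the local contractibility of homeomorphism groups to $M$, since its constants degenerate under collapse.
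Instead we reparametrize $M$ by explicit products of lifted isotopies, and all constants depend only on $X$.
The formulas are modeled on the meshing and wrapping constructions of \v Cernavski\u\i\ \cite{Ce}, Edwards--Kirby \cite{EK}, and Siebenmann \cite{Si}.

We do not prove that $f$ can be made locally trivial over the strata.
This is not a formal consequence of approximate lifting (see \cite{HTW}), and we leave it open.

\begin{prob}
Can the map of Theorem \ref{thm:main} be chosen to be a fiber bundle over every extremal stratum?
\end{prob}

After fixing conventions in Sec.\ \ref{sec:nac}, we collect the facts on stratified sets and regular maps in Sec.\ \ref{sec:pre}.
Theorems \ref{thm:main} and \ref{thm:uni} are deduced from the gluing theorem in Sec.\ \ref{sec:prf}, and the corollaries are proved in Sec.\ \ref{sec:cor}.
The proof of the gluing theorem, which is purely topological, occupies Sec.\ \ref{sec:glu}.

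\section{Notation and conventions}\label{sec:nac}

We write $A^\varepsilon$ for the $\varepsilon$-neighborhood of a set $A$ and $|\cdot|$ for the maximum norm on $\R^k$.
Composition of maps is often denoted by juxtaposition.

The space $X$ is fixed, and ``$M$ is sufficiently close'' means that $\mu$ is small enough depending on all the choices made so far.
Since $X$ is compact, finite-dimensional, and locally contractible, it is a Euclidean neighborhood retract.
Hence we may assume that $\theta$ is continuous.
For the same reason, a continuous map to $X$ defined on a closed subset of $M$ and close to $\theta$ extends to a map on $M$ close to $\theta$, with estimates depending only on $X$.
A hat on a point or on a map made of distance functions denotes its natural lift to $M$.

From now on an \textit{isotopy} is a continuous family of homeomorphisms $g=(g_{\lambda,s})$, where $\lambda$ ranges over a compact metric space, $s\in[0,1]$, and $g_{\lambda,0}=\id$.
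Products and inverses are taken parameterwise, and estimates are uniform in the parameters.
An isotopy \textit{in} an open set $V$ is one supported in a compact subset of $V$; it is extended by the identity outside $V$.
Given $N$, the \textit{stages} $g_i$ and the \textit{steps} $e_i$ of $g$ are the isotopies
\[(g_i)_{\lambda,s}:=g_{\lambda,\min\{s,i/N\}},\qquad e_i:=g_{i-1}^{-1}g_i.\]
Thus $g=e_1\cdots e_N$, and the steps are close to the identity when $N$ is large.

\section{Preliminaries}\label{sec:pre}

\subsection{Stratified sets}

Strata are taken to be connected, and a homeomorphism is \textit{stratified} if it preserves each of them.
Let $cL$ denote the open cone with vertex $o$ over a compact space $L$; if $L=\emptyset$ it is a point.

A \textit{chart} is an open set identified with $Q\times cL$, where $Q\subset\R^k$ is an open box, with the following property.
Write its coordinates as $(x,r,l)$, where $r\ge0$ is the radial coordinate and $l\in L$.
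Then the \textit{spine} $S:=\{r=0\}$ lies in one stratum, and for $r>0$ the stratum containing $(x,r,l)$ depends only on $l$.
A \textit{subchart} is a subset $\{x\in Q',\ r<c\}$ with $Q'\subset Q$ an open box.
The chart is \textit{normal} if $S$ is open in a $k$-dimensional stratum and all other points lie in strata of higher dimension.

In a CS set in the sense of Siebenmann \cite{Si}, every point lies on the spine of a normal chart.
Our CS sets are finite-dimensional.
The extremal stratification of $X$ has finitely many strata, every extremal subset is a union of strata (\cite{PP}), and it makes $X$ a CS set (\cite[1.1]{F:cs}).

We use Siebenmann's deformation theorem in the following form.

\begin{thm}[{\cite[2.3, 5.10]{Si}}]\label{thm:def}
In a CS set, let $C$ be compact, $B$ closed, and $O$ an open neighborhood of $B\cap C$.
To each stratified homeomorphism $e$ supported in $C$ and sufficiently close to the identity, one can assign a stratified homeomorphism $e'$, supported in a fixed compact subset of $O$, such that $e'=e$ on $B$.
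The assignment is continuous and fixes the identity.
\end{thm}

(One deforms $e$ to the identity on the part of $B$ near $C$, relative to the complement of a small neighborhood of $C$.)

\begin{lem}\label{lem:frag}
A stratified isotopy in a union of open sets $V_\alpha$ is a finite product of stratified isotopies, each of which is in some $V_\alpha$.
\end{lem}

\begin{proof}
It suffices to treat two sets.
Let $C$ be the support, let $B\subset V_1$ be a compact neighborhood of $C\setminus V_2$, and put $O:=V_1\cap(\Int B\cup V_2)$.
Each sufficiently small step factors as $e=e'(e'^{-1}e)$, where the first factor is in $V_1$ and the second is in $V_2$.
\end{proof}

\subsection{Homogeneous maps}

Let $f:W\to Y$ be a continuous map between compact metric spaces, and let $U\subset Y$ be an open subset with the structure of a CS set.

\begin{dfn}
An isotopy $g$ in an open set $V\subset Y$ is \textit{liftable over $V$} if for any $\eta>0$ there is an isotopy $\hat g$ in $f^{-1}(V)$ with $d(f\hat g,gf)<\eta$.
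We call $\hat g$ a \textit{lift} with \textit{error} less than $\eta$.
The map $f$ is \textit{homogeneous over $U$} if, for every open $V\subset U$, every stratified isotopy in $V$ is liftable over $V$.
\end{dfn}

Thus $(\ast)$ says that $f$ is homogeneous over $X$.
The following properties will be used throughout.

\begin{enumerate}
\item[(H1)] Among the isotopies in $V$, those liftable over $V$ are closed under products, inverses, and uniform limits.
\item[(H2)] It suffices to check homogeneity for $V$ in a basis of $U$.
Hence it is a local property on $U$.
It depends only on the restriction $f^{-1}(U)\to U$, and holds if this is a fiber bundle.
\item[(H3)] If $f$ is homogeneous over $U$, so is $fH$ for any homeomorphism $H$ of $W$, and so is any uniform limit of such maps.
\end{enumerate}

Indeed, (H1) follows from uniform continuity, and (H2) from (H1) and Lemma \ref{lem:frag}.
For (H3), let $g$ be an isotopy in $V'$ with $\bar V'\subset V$ and let $\hat g$ be a lift in $f^{-1}(V')$.
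If $fH_i\to f''$, then for large $i$ the isotopy $H_i^{-1}\hat gH_i$ is in $f''^{-1}(V)$ and is a lift for $f''$ with almost the same error.

\subsection{Regular maps}

We need only the following properties of Perelman's regular admissible maps $X\supset O\to\R^k$; see \cite{Per:mor}, \cite{Per:col}, \cite{K}, and the summaries in \cite[\S3]{F:good}, \cite[\S2]{F:cs}.
Regularity is an open condition and implies $k\le\dim X$.
A distance function is regular at its noncritical points.
A regular map is a topological submersion with MCS fibers, and a proper one is a fiber bundle.
If $\varphi$ is regular near a compact set $C$ and $M$ is sufficiently close, then $\hat\varphi$ is regular on $\theta^{-1}(C)$ and is as close to $\varphi\theta$ as we wish.

\begin{thm}[{\cite[1.3]{Per:mor}, \cite[\S9]{K}; see \cite[\S2]{F:cs}}]\label{thm:can}
Let $\varphi$ be a map to $\R^{k_0}$ regular at $p\in X$, where $k_0\ge0$.
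Then $p$ is the center of an arbitrarily small chart $K=\{|x|<a,\ r<a\}$, with spine $S$ of dimension $k\ge k_0$, such that
\begin{enumerate}
\item the first $k_0$ coordinates of $x$ are $\varphi-\varphi(p)$;
\item $x$ is regular on $K$;
\item either $L=\emptyset$, or $(x,r)$ is admissible on $K$ and regular on $K\setminus S$.
\end{enumerate}
\end{thm}

Such a $K$ is called a \textit{canonical neighborhood}.
For $b<a$ we put $K_b:=\{|x|<b,\ r<b\}$.
Its lift has the following standard description, where $\hat r:=0$ if $L=\emptyset$.

\begin{lem}\label{lem:tube}
Let $0<\rho<b<b'<a$ and let $M$ be sufficiently close.
Then
\[\{z\in\theta^{-1}(\bar K_{b'})\mid|\hat x(z)|\le b,\ \hat r(z)\le b\}\cong[-b,b]^k\times N\]
for a compact space $N$, with $\hat x$ as the first projection.
The part $\{\hat r\ge\rho\}$ corresponds to $[-b,b]^k\times\hat L\times[\rho,b]$ for a subset $\hat L\times[\rho,b]$ of $N$, with $\hat r$ as the last coordinate.
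\end{lem}

\begin{proof}
The map $(\hat x,\hat r)$ is proper and regular, hence a trivial bundle, over a neighborhood of $[-b,b]^k\times[\rho,b]$.
Since $\hat x$ is a topological submersion with MCS fibers, the union lemma \cite[6.9]{Si} (see \cite[\S4.1]{K}) extends this product structure, as a trivialization of $\hat x$, over the remaining compact part.
\end{proof}

Finally, recall that a closed set $Z\subset X$ is \textit{extremal} if, for any $q\notin Z$, every local minimum point of $d(q,\cdot)|_Z$ is a critical point of $d(q,\cdot)$.

\section{Proof of the main theorem}\label{sec:prf}

We begin with the statement of the gluing theorem, which is proved in Sec.\ \ref{sec:glu}.
It is essential that $\delta$ does not depend on $W$.

\begin{thm}\label{thm:glu}
Let $Y$ be a compact metric space, $U\subset Y$ an open CS set, $C\subset U$ compact, and $\varepsilon>0$.
Then there is $\delta>0$ with the following property.
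Let $W$ be a compact metric space, and let $f,f':W\to Y$ be homogeneous over $U$ with $d(f,f')<\delta$.
Then there are homeomorphisms $H_i$ of $W$ such that $fH_i$ converges uniformly to a map $f''$ satisfying
\[d(f'',f)<\varepsilon,\qquad f''=f'\ \text{ on }f'^{-1}(C).\]
\end{thm}

Theorem \ref{thm:uni} is the special case $C=U=Y=X$.

\begin{dfn}
An open set $V\subset X$ is \textit{good} if, for any $\varepsilon>0$, every sufficiently close $M$ admits a continuous map $f:M\to X$ that is homogeneous over $V$ and $\varepsilon$-close to $\theta$.
A point is \textit{good} if it lies in a good open set.
\end{dfn}

We have to show that $X$ is good.

\begin{lem}\label{lem:union}
A compact set of good points has a good neighborhood.
\end{lem}

\begin{proof}
By induction it suffices to treat a compact set covered by two good sets $V_1$, $V_2$.
Cover it by open sets $O_1$, $O_2$ such that $\bar O_i$ has a compact neighborhood $C_i\subset V_i$.
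Let $f_i$ be homogeneous over $V_i$ and very close to $\theta$.
Apply Theorem \ref{thm:glu} with $U=V_1\cap V_2$ and $C=C_1\cap C_2$.
We get a map $f_1''$ close to $\theta$ that equals $f_2$ on $f_2^{-1}(C)$.
By (H3) it is homogeneous over all of $V_1$.

Define $f:=f_1''$ on $f_2^{-1}(C_1)$ and $f:=f_2$ on $f_2^{-1}(C_2)$, and extend $f$ to a map on $M$ close to $\theta$.
If all these maps are close enough to $\theta$, the preimages of $O_i$ under each of them lie in $f_2^{-1}(C_i)$.
Hence $f$ is homogeneous over $O_1\cup O_2$ by (H2).
\end{proof}

Let $V=Q\times cL$ be a chart and $\gamma$ an isotopy in $Q$.
Let $\chi(r)$ be a continuous compactly supported function with values in $[0,1]$, equal to $1$ near $r=0$.
Then
\[\gamma^\chi_{\lambda,s}(x,r,l):=(\gamma_{\lambda,\chi(r)s}(x),r,l)\]
is a stratified isotopy in $V$.
We call it a \textit{horizontal} isotopy.
The next claim extends a homogeneous map across a spine, retaining the lifts of horizontal isotopies.

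\begin{clm}\label{clm:key}
Let $K$ be a canonical neighborhood with $L\neq\emptyset$ such that every point of $K\setminus S$ is good.
Let $0<b<a$ and $\varepsilon>0$.
If $M$ is sufficiently close, there is a continuous map $\Phi:M\to X$ with $d(\Phi,\theta)<\varepsilon$ such that
\begin{enumerate}
\item $\Phi$ is homogeneous over $K_b\setminus S$;
\item every horizontal isotopy in a subchart $V\subset K_b$ is liftable over $V$.
\end{enumerate}
\end{clm}

\begin{proof}
Fix $b<b_1<b_2<b_3<b_4<a$, and then $\rho>0$ much smaller than $b$ and the gaps between these numbers.
By Lemma \ref{lem:union} there is $f:M\to X$, as close to $\theta$ as we wish, that is homogeneous over a neighborhood of $\bar K_{b_3}\cap\{r\ge\rho\}$.
On $W:=\theta^{-1}(\bar K_{b_4})$ consider the maps
\[\Psi_0:=(\hat x,\hat r),\qquad\Psi_1:=(x,r)\circ f\]
into a fixed large cube in $\R^{k+1}$.
They are as close to each other as we wish.

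Both are homogeneous over the manifold $U:=(-b_3,b_3)^k\times(\rho,b_3)$.
For $\Psi_0$ this follows from Lemma \ref{lem:tube}.
For $\Psi_1$, an isotopy in $U$ induces a stratified isotopy of $X$ preserving $l$, which we lift along $f$.
Apply Theorem \ref{thm:glu} with $C:=[-b_2,b_2]^k\times[2\rho,b_2]$.
We obtain
\[\Psi=(\xi,\zeta)=\lim\Psi_0H_i,\qquad d(\Psi,\Psi_1)<\rho,\qquad\Psi=\Psi_1\text{ on }\Psi_1^{-1}(C).\]

On the closed set $A:=\{|\xi|\le b_1,\ \zeta\le b_1\}$ we have $\Psi=\Psi_1$ wherever $\zeta\ge3\rho$.
Define $\Phi$ on $A$ by
\[\Phi:=
\begin{cases}
(\xi,o)&\text{if }\zeta\le3\rho,\\
(\xi,\ \zeta-3\rho,\ l\circ f)&\text{if }\zeta>3\rho.
\end{cases}\]
This map is continuous, and it is as close to $\theta$ as we wish if $\rho$ is small.
Extend it to a map on $M$ close to $\theta$.
Since $A$ contains $\theta^{-1}(K_{(b+b_1)/2})$, we may assume that $\Phi^{-1}(K_b)$ lies in the interior of $A$ in $M$.
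Over $K_b\setminus S$, the map $\Phi$ is the restriction of $f$ over $\{|x|<b,\ 3\rho<r<b+3\rho\}$ followed by a shift of $r$.
This proves (1).

Let $\gamma^\chi$ be horizontal in $V$.
Choose another cutoff function $\chi'$ supported in $[0,\tau]$, with $\tau$ small.
By Lemma \ref{lem:tube}, the isotopy
\[(x,t)\mapsto\bigl(\gamma_{\lambda,\chi'(\max\{t-3\rho,0\})s}(x),\,t\bigr)\]
has an exact lift $\Gamma$ along $\Psi_0$, supported in $\{\hat x\in\supp\gamma,\ \hat r\le3\rho+\tau\}$.
For large $i$, the isotopy $\Gamma_i:=H_i^{-1}\Gamma H_i$ is a lift along $\Psi$ with small error, and it is compactly supported in $\Phi^{-1}(V\cap\{r<2\tau\})$.
In particular it extends to $M$ by the identity.
On its support, $\Phi\Gamma_i$ and $\gamma^{\chi'}\Phi$ take values in $\{r<2\tau\}$ and have almost the same $x$-coordinate.
Hence $d(\Phi\Gamma_i,\gamma^{\chi'}\Phi)$ is arbitrarily small if we take first $\tau$ small and then $i$ large.

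Finally, $(\gamma^{\chi'})^{-1}\gamma^\chi$ is a stratified isotopy in $V\setminus S$, so it is liftable by (1).
The product of $\Gamma_i$ with a sufficiently accurate lift of it is a lift of $\gamma^\chi$ with small error.
\end{proof}

The next lemma reduces isotopies preserving the spine to those covered by the claim.
Ordinary isotopy extension is not enough for this, because it gives no control in the $x$-direction.

\begin{lem}\label{lem:thin}
Let $V=Q\times cL$ be a chart in $X$, and let $g$ be a stratified isotopy in $V$ fixing the spine $S$ pointwise.
Then $g$ is a uniform limit of stratified isotopies in $V\setminus S$.
\end{lem}

\begin{proof}
Fix an open box $Q_0$, relatively compact in $Q$, such that $g$ is in $Q_0\times cL$.
Let $\varepsilon>0$.
We construct a stratified isotopy $g''$ in $Q_0\times cL$ that equals $g$ near $S$, is supported in $\{r<\varepsilon\}$, and changes $x$ by at most $3\varepsilon$.
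Then $g''^{-1}g$ is in $V\setminus S$ and tends to $g$ as $\varepsilon\to0$.

Replace $r$ on $V\setminus S$ by a decreasing function $t(r)$ with range $\R$, so that $t\to\infty$ at $S$.
Since $g$ is compactly supported and fixes $S$, we can choose the levels of $t$ successively so that $g$ changes $t$ by at most $1$.
After adding a constant to $t$, we may also assume that $g$ changes $x$ by at most $\varepsilon$ on $\{t\ge-20\}$.

Take $N$ large and apply Theorem \ref{thm:def} to the steps $e_i$ of $g$.
This gives isotopies $e_i'$ in $Q_0\times cL$, close to the identity, which are the identity on $\{t\le0\}$ and equal $e_i$ on $\{t\ge1\}$.
Thus $b_i:=g_{i-1}e_i'$ satisfies
\[b_i=g_{i-1}\text{ on }\{t\le0\},\qquad b_i=g_i\text{ on }\{t\ge1\},\]
and changes $x$ by at most $2\varepsilon$ on $\{t\ge-2\}$.

We place translated copies of the $b_i$ side by side.
Let $T(t):=t+20$, and write $\alpha^T:=T^{-1}\alpha T$ for an isotopy $\alpha$ of $V\setminus S$.
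Let $\sigma$ be the homeomorphism of the $t$-line that is the identity for $t\le-8$, equals $T$ for $t\ge-7$, and is affine in between.
The isotopy $\sigma^{-1}g_i\sigma$ equals $g_i$ on $\{t\le-9\}$ and $g_i^T$ on $\{t\ge-6\}$.
Therefore
\[c_i:=g_i^T(\sigma^{-1}g_i\sigma)^{-1}g_i\]
has the opposite behavior:
\[c_i=g_i^T\text{ on }\{t\le-9\},\qquad c_i=g_i\text{ on }\{t\ge-4\}.\]
It changes $x$ by at most $3\varepsilon$ on $\{-10\le t\le-2\}$.
It agrees with $b_{i+1}$ on the level $t=-2$ and with $b_i^T$ on the level $t=-10$.

If two isotopies $\alpha,\beta$ agree on a level of $t$, then $\alpha^{-1}\beta$ preserves both sides of it.
Hence using $\alpha$ on one side and $\beta$ on the other defines an isotopy.
In this way let $g'$ be
\[b_N\text{ for }t\ge-2,\quad c_{N-1}\text{ for }-10\le t\le-2,\quad b_{N-1}^T\text{ for }-22\le t\le-10,\]
then $c_{N-2}^T$ for $-30\le t\le-22$, and so on, ending with the translate of $b_1$ on the remaining half-line.
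Then $g'$ equals $g$ on $\{t\ge1\}$, is the identity on $\{t\le-20N\}$, and changes $x$ by at most $3\varepsilon$.

Take a large $R$ and a homeomorphism $\omega$ of the $t$-line that is the identity for $t\ge R+1$ and sends $-20N$ to $R$.
Then $g'':=\omega g'\omega^{-1}$, extended by the identity on $S$, has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $Z$ be the closed set of points that are not good.
By Lemma \ref{lem:union} it suffices to show $Z=\emptyset$.
A canonical neighborhood with $L=\emptyset$ does not meet $Z$, since $x^{-1}\hat x$ is a bundle over each $K_b$ and is close to $\theta$.

\textit{Step 1. If a canonical neighborhood satisfies $Z\cap K\subset S$, then $Z\cap K$ is empty or equal to $S$.}

Suppose $q\in S$ is good and let $p\in S$.
Take $b$ with $p,q\in K_b$, and a horizontal isotopy in $K_b$ whose final map $G$ sends $p$ to $q$.
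By Claim \ref{clm:key}, every sufficiently close $M$ has a homeomorphism $\hat G$ with $d(\theta\hat G,G\theta)$ as small as we wish.
Let $f$ be close to $\theta$ and homogeneous over a fixed good neighborhood $V$ of $q$.
Then $G^{-1}f\hat G$ is close to $\theta$ and homogeneous over $G^{-1}(V)$.
Hence $p$ is good.

\textit{Step 2. The set $Z$ is extremal} (cf.\ \cite[2.3]{Per:col}).

We show by reverse induction on $k_0$ that if a map $\varphi$ to $\R^{k_0}$ is regular at $p\in Z$, then $\varphi|_Z$ is open at $p$.
This is vacuous for $k_0>\dim X$.
Let $K$ be an arbitrarily small neighborhood given by Theorem \ref{thm:can}.
It suffices to show $x(Z\cap K)=(-a,a)^k$.
If $Z\cap K\subset S$, this follows from Step 1.
Otherwise, consider the map
\[(x,r):Z\cap(K\setminus S)\to(-a,a)^k\times(0,a).\]
It is proper, and it is open by the induction hypothesis, so it is onto.
This completes the induction.
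In particular, a distance function that is noncritical at $p\in Z$ cannot have a local minimum on $Z$ at $p$.

\textit{Step 3. The set $Z$ is empty.}

Suppose not.
Among the canonical neighborhoods centered at points of $Z$, choose $K$ with $k$ maximal.
At a point of $Z\cap(K\setminus S)$, Theorem \ref{thm:can} applied to $(x,r)$ would give a larger $k$.
Hence $Z\cap K=S$ by Step 1.

Let $\Phi$ be as in Claim \ref{clm:key}, and let $g$ be a stratified isotopy in a subchart $V\subset K_b$.
By Step 2, $g$ preserves $Z$, so it restricts to an isotopy $\gamma$ of the spine of $V$.
Let $\gamma^\chi$ be a horizontal extension in $V$.
Then $(\gamma^\chi)^{-1}g$ fixes the spine pointwise, and is therefore liftable over $V$ by Lemma \ref{lem:thin}, Claim \ref{clm:key}(1), and (H1).
By Claim \ref{clm:key}(2), so is $g$.
The subcharts and the open subsets of $K_b\setminus S$ form a basis of $K_b$, so $\Phi$ is homogeneous over $K_b$ by (H2).
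Thus $K_b$ is good, a contradiction.
\end{proof}

\section{Proofs of the corollaries}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:hlp}]
Say that $h$ is \textit{realizable} if for any $\eta>0$ there is a stratified isotopy $g$ with parameter space $\Lambda$ such that
\[d\bigl(g_{\lambda,s}(h(\lambda,0)),h(\lambda,s)\bigr)<\eta.\]
In that case $\hat h(\lambda,s):=\hat g_{\lambda,s}(\hat h_0(\lambda))$ is the desired homotopy.
We prove by reverse induction on $k$ that $h$ is realizable if its image lies in strata of dimension $\ge k$.

Suppose first that the image lies in a normal chart $\R^m\times cL$ with $m\ge k$.
Composing with a family of translations of $\R^m$, cut off far away, we may assume that $x$ is constant along each track.
Tracks starting on the spine are then constant.
By compactness, those starting in $\{r\le2\rho\}$ have diameter less than $\eta$ for small $\rho$.
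On $\{\lambda\mid r(h(\lambda,0))\ge\rho\}$, the induction hypothesis gives an isotopy $g'$ realizing $h$ within $\eta$.
Let $\beta:\Lambda\to[0,1]$ be continuous, equal to $0$ where $r(h(\lambda,0))\le\rho$ and to $1$ where $r(h(\lambda,0))\ge2\rho$.
Then $g'_{\lambda,\beta(\lambda)s}$, extended by the identity, realizes $h$ within $2\eta$.

In general, a subdivision of $[0,1]$ and partitions of unity on $\Lambda$ give continuous functions $0=\tau_0\le\dots\le\tau_N=1$ on $\Lambda$ with the following property.
For $\lambda$ in the closure of $\{\tau_{i-1}<\tau_i\}$, the homotopy
\[(\lambda,s)\mapsto h\bigl(\lambda,\min\{\tau_{i-1}(\lambda)+s,\tau_i(\lambda)\}\bigr)\]
lies in a single chart as above.
Realize it by an isotopy $g^i$.
Run $g^i$ during the time interval $[\tau_{i-1}(\lambda),\tau_i(\lambda)]$ and keep it stationary afterwards.
This defines an isotopy $G^i$ for all $\lambda\in\Lambda$.
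The product $G^N\cdots G^1$ realizes $h$, provided the accuracies are chosen in the order $i=N,\dots,1$.
\end{proof}

For the second corollary we use a standard engulfing argument (cf.\ \cite{Kw}).

\begin{lem}\label{lem:eng}
Let $C\subset A\subset B\subset M$ with $A$ and $B$ open.
Suppose that
\begin{enumerate}
\item any compact subset of $A$ is mapped into $C$ by a homeomorphism compactly supported in $A$;
\item any compact subset of $B$ is mapped into $A$ by a homeomorphism compactly supported in $B$ and fixing $C$ pointwise.
\end{enumerate}
Then $A$ is homeomorphic to $B$.
\end{lem}

\begin{proof}
Given compact sets $P\subset A$ and $Q\subset B$, choose $\alpha$ for $P$ by (1), and $\beta$ for $Q\cup\supp\alpha$ by (2).
Then $h:=\alpha^{-1}\beta^{-1}\alpha$ fixes $P$ pointwise and $h(A)\supset Q$.
Now exhaust $B$ by compact sets $Q_i$.
Choose such maps $h_i$ successively so that $G_i:=h_1\cdots h_i$ satisfies $G_i(A)\supset Q_i$, and so that $h_{i+1}$ fixes a compact set $P_i\supset G_i^{-1}(Q_i)$, where the $P_i$ increase and their interiors cover $A$.
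The maps $G_i|_A$ stabilize to a homeomorphism onto $B$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fib}]
Let $V'\subset V$ be normal charts at $p\in E$.
Both are stratified cones with vertex $p$.
Lifting radial isotopies of these cones, we can apply Lemma \ref{lem:eng} to $A=f^{-1}(V')$ and $B=f^{-1}(V)$, with $C$ the preimage of a small compact neighborhood of $p$.
Any two normal charts at $p$ contain a third, so the homeomorphism type of $f^{-1}(V)$ depends only on $p$.
Since $V$ is also a normal chart at each point of its spine, this type is locally constant on $E$, hence constant.

Fix a canonical neighborhood $K$ that is a normal chart at some point of $E$ (\cite[\S3, Step 1]{F:cs}).
Fix $b<a$ and put
\[F_E:=\{\hat x=0,\ \hat r<b\}.\]
By Lemma \ref{lem:tube} with $\rho=b/10$, the set $B:=\{|\hat x|<b,\ \hat r<b\}$ is homeomorphic to $\R^{\dim E}\times F_E$.
Its product structure also gives condition (2) of Lemma \ref{lem:eng} for $A=f^{-1}(K_{b/2})$ and $C=f^{-1}(\bar K_{b/8})$, provided $\varepsilon$ and $\mu$ are small.
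Condition (1) holds as before.
As there are finitely many strata, the first assertion follows.

Next let $R$ be so small that $d(p,\cdot)$ has no critical points on $\bar B(p,2R)\setminus\{p\}$.
Choose a normal chart $V$ at $p$ and $R'>0$ with $B(p,4R')\subset V\subset B(p,R/2)$.
If $M$ is sufficiently close, $d(\hat p,\cdot)$ is a trivial bundle over $[R',R]$.
Since $F_E$ does not depend on $f$, we may also assume that $d(f,\theta)$ is much smaller than $R'$.
Then Lemma \ref{lem:eng} applies to $f^{-1}(\bar B(p,R'/2))\subset f^{-1}(V)\subset B(\hat p,R)$.
\end{proof}

\section{Proof of the gluing theorem}\label{sec:glu}

It remains to prove Theorem \ref{thm:glu}.
Throughout this section, $f$, $f'$, and $f_j$ are maps $W\to Y$ homogeneous over $U$, and the constants $\delta$ are independent of them and of $W$.
Every homeomorphism of $W$ constructed below is a finite product of lifts along $f$ and $f'$ and their inverses.
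In particular it is compactly supported in $f^{-1}(U)\cup f'^{-1}(U)$.

Let $s$ be the final map of a stratified isotopy in $U$.
Let $\hat s$ and $\hat s'$ be the final maps of lifts along $f$ and $f'$, respectively, and put $E:=\hat s^{-1}\hat s'$.
For $z\in W$ and $y:=\hat s'(z)$ we have
\begin{equation}\label{eq:pair}
\bigl(fE(z),\,f'(z)\bigr)\approx\bigl(s^{-1}f(y),\,s^{-1}f'(y)\bigr),
\end{equation}
with an error that we can make arbitrarily small.
Thus replacing $f$ by $fE$ reduces the discrepancy between the two maps wherever $s$ expands.
A single $s$ can expand strongly only on a small set, so we have to combine many of them.

\subsection{Matching one function}

A \textit{collar function} is a continuous function $u:Y\to[-4,4]$ together with an identification
\[U\supset u^{-1}([-3,3])\cong P\times[-3,3]\]
under which $u$ is the projection and each \textit{line} $\{p\}\times[-3,3]$ lies in one stratum.
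A compactly supported homeomorphism $s$ of $(-3,3)$ acts on $Y$ along the lines.
We join it to the identity by the linear isotopy.
Let $\mathcal S_w$ be the set of such $s$ for which $|s(t)-t|\le2w$ and $s^{-1}$ is $2$-Lipschitz.

\begin{lem}\label{lem:one}
Let $u$ be a collar function and $0<w<1/4$, and suppose $d(uf,uf')\le w/200$.
For any $\eta>0$ there is a homeomorphism $H$ of $W$ with the following properties.
\begin{enumerate}
\item If $|uf'(z)|\le2$, then $|ufH(z)-uf'(z)|<\eta$.
\item For each $z$, the points $f'(z)$ and $fH(z)$ are joined by a chain of at most three links.
Each link is an unordered pair of points $\eta$-close to $\{s^{-1}f(y),s^{-1}f'(y)\}$ for some $y\in W$ and $s\in\mathcal S_w$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $\tau=4/N<\min\{w,\eta\}$ and put $t_i:=-2+i\tau$ for $0\le i\le N$.
Let $s_i$ map $[t_i-2\tau,t_i+2\tau]$ affinely onto $[t_i-2w,t_i+2w]$, be the identity outside $[t_i-4w,t_i+4w]$, and be affine on the two remaining intervals.
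For $i<N$ define
\[\sigma_i:=s_{i+1}\text{ for }t\le t_i+0.4\tau,\qquad\sigma_i:=s_i\text{ for }t\ge t_i+0.6\tau,\]
and interpolate affinely.
The slope of the middle piece is $(1.2w-\tau)/(0.2\tau)\ge w/\tau$.
Thus $s_i$, $\sigma_i$, $s_{i+1}$ belong to $\mathcal S_w$ and have slope at least $w/\tau$ on $I_i:=[t_i-\tau,t_i+2\tau]$.

Put $a_i:=s_i^{-1}\sigma_i$ and $b_i:=\sigma_i^{-1}s_{i+1}$.
Choose lifts along $f$ such that
\[\hat a_i=\id\text{ on }\{uf\ge t_i+0.65\tau\},\qquad\hat b_i=\id\text{ on }\{uf\le t_i+0.35\tau\}.\]
Starting from any lift $\hat s_0$, define $\hat\sigma_i:=\hat s_i\hat a_i$ and $\hat s_{i+1}:=\hat\sigma_i\hat b_i$.
Do the same along $f'$.
There are finitely many factors, so all errors can be made as small as we wish.
Set
\[E_i:=\hat s_i^{-1}\hat s_i',\qquad J_i:=\hat\sigma_i^{-1}\hat\sigma_i',\qquad v:=uf'.\]

Let $\pi_i:\R\to I_i$ be the nearest point projection.
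For $s=s_i,\sigma_i,s_{i+1}$, the function $\pi_is^{-1}$ is $(\tau/w)$-Lipschitz.
Hence \eqref{eq:pair} gives
\begin{equation}\label{eq:clamp}
|\pi_iufE-\pi_iv|<\tau/100\quad\text{on }W\qquad(E=E_i,J_i,E_{i+1}).
\end{equation}
We have $J_i=\hat a_i^{-1}E_i\hat a_i'$ and $E_{i+1}=\hat b_i^{-1}J_i\hat b_i'$.
By \eqref{eq:clamp} and the choice of supports, the following equalities hold exactly:
\[J_i=E_i\text{ on }\{v\ge t_i+0.7\tau\},\qquad J_i=E_{i+1}\text{ on }\{v\le t_i+0.3\tau\}.\]
Put $D_i:=J_i^{-1}E_{i+1}$.
By \eqref{eq:clamp} it changes $\pi_iv$ by less than $\tau/50$.
Therefore
\begin{equation}\label{eq:D}
D_i=\id\text{ on }\{v\le t_i+0.3\tau\},\qquad E_iD_i=E_{i+1}\text{ on }\{v\ge t_i+0.8\tau\}.
\end{equation}

Let $H_i:=E_0D_0\cdots D_{i-1}$.
We claim that $H_i=E_i$ on $\{v\ge t_i-0.2\tau\}$.
This is clear for $i=0$.
If it holds for $i$, then $H_{i+1}=E_iD_i$ on $\{v\ge t_i\}$, because $D_i$ maps this set into $\{v\ge t_i-0.02\tau\}$.
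By \eqref{eq:D} the claim follows for $i+1$.

Using \eqref{eq:D} once more, we see that $H:=H_N$ is given by
\[H=
\begin{cases}
E_0&\text{on }\{v\le-2\},\\
E_iJ_i^{-1}E_{i+1}&\text{on }\{t_i\le v\le t_{i+1}\},\\
E_N&\text{on }\{v\ge2\}.
\end{cases}\]
In the middle case put $z':=D_i(z)$ and consider the chain
\[f'(z),\qquad fE_{i+1}(z)=fJ_i(z'),\qquad f'(z'),\qquad fE_i(z')=fH(z).\]
Applying \eqref{eq:clamp} to its links proves (1), and applying \eqref{eq:pair} proves (2).
In the other two cases one link suffices.
\end{proof}

It is convenient to keep track of arbitrarily small errors by sequences.
Fix $f'$.
Let $\psi$ be a continuous map from $Y$ to a metric space and let $A\subset Y$.
A sequence $(f_j)$ \textit{matches $\psi$ over $A$} if $d(\psi f_j,\psi f')\to0$ uniformly on $f'^{-1}(A)$.
When $\psi=\id_Y$ we simply say that it \textit{matches over $A$}.

\begin{lem}\label{lem:move}
For any collar function $u$ and $\varepsilon>0$, there is $\delta>0$ such that the following holds.
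If $d(f_j,f')<\delta$ for all $j$, then there are homeomorphisms $H_j$ with $d(f_jH_j,f')<\varepsilon$ such that
\begin{enumerate}
\item $(f_jH_j)$ matches $u$ over $\{|u|\le2\}$;
\item $(f_jH_j)$ matches $\psi$ over $A$, provided $(f_j)$ matches $\psi$ over $A^\varepsilon$ and $\psi$ is either the identity or constant on each segment of a line contained in $A^\varepsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $w$ so that segments of lines of $u$-length $2w$ have diameter less than $\varepsilon/20$.
Choose $\delta<\varepsilon/20$ so that $d(uf_j,uf')\le w/200$.
Apply Lemma \ref{lem:one} with $\eta=\eta_j\to0$, where $\eta_j<\varepsilon/20$.
This gives (1).
Each link has length less than $\varepsilon/4$, so $d(f_jH_j,f')<\varepsilon$.
Moreover the points $f_j(y)$, $f'(y)$ occurring in the chain, and the segments along which $s^{-1}$ moves them, are within $\varepsilon$ of $f'(z)$.
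Since the maps $s^{-1}$, $s\in\mathcal S_w$, are equicontinuous on $Y$, (2) follows link by link.
\end{proof}

\subsection{Matching over a compact set}

Call a compact set $C\subset U$ \textit{squeezable} if for any $\varepsilon>0$ there is $\delta>0$ with the following property.
Whenever $d(f_j,f')<\delta$ for all $j$, there are homeomorphisms $H_j$ such that
\begin{itemize}
\item $d(f_jH_j,f')<\varepsilon$ and $(f_jH_j)$ matches over $C$;
\item $(f_jH_j)$ matches over every set $A$ such that $(f_j)$ matches over $A^\varepsilon$.
\end{itemize}

Finitely many such modifications, and those of Lemma \ref{lem:move}, can be performed in succession.
One chooses the constants backwards, taking each $\varepsilon$ smaller than the $\delta$ of the next modification.
The matchings already achieved then survive on slightly smaller sets.
In particular, a compact set covered by the interiors of squeezable sets is squeezable.

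\begin{lem}\label{lem:sq}
Every compact subset of $U$ is squeezable.
\end{lem}

\begin{proof}
We show by reverse induction on $k$ that each point of a $k$-dimensional stratum has a squeezable neighborhood.
Take a normal chart $\R^k\times cL$ centered at the point, with $r\in[0,\infty)$, and put $B_b:=\{|x|\le b,\ r\le b\}$.
We prove that $B_1$ is squeezable.
Extend $x|_{B_3}$ continuously to $Y$ when speaking of matching it.

First we find, for each $1\le i\le k$, a collar function $u_i$ such that on $B_3$ we have $u_i=x_i$ and the lines are the $x_i$-lines.
Write the chart as $\R\times(\R^{k-1}\times cL)$, where the first coordinate is $x_i$.
The second factor is a cone with radial coordinate $\nu:=\max\{r,|x_m|\ (m\neq i)\}$.
Put
\[u_i:=\min\{x_i,\ 20-x_i,\ 10-\nu\},\]
truncated to $[-4,4]$ and extended by $-4$ outside the chart.
In the half-plane of $(x_i,\nu)$, the level $t\in[-3,3]$ is an arc consisting of three sides of the rectangle $[t,20-t]\times[0,10-t]$.
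Identify these arcs with each other piecewise linearly, preserving $\nu$ where $\nu\le6$.
This induces the required product structure in the chart.

Now let $\varepsilon>0$.
If $L=\emptyset$, it suffices to apply Lemma \ref{lem:move} to $u_1,\dots,u_k$ in succession.
Otherwise, take $0<\rho<1/4$ and a continuous map $c:Y\to Y$ such that
\begin{itemize}
\item $c$ is the identity outside $\{|x|\le2,\ r\le4\rho\}$;
\item $c$ fixes the spine, preserves $x$ and $l$, and is monotone in $r$;
\item $c$ sends $\{|x|\le3/2,\ r\le3\rho\}$ into the spine.
\end{itemize}
We take $\rho$ so small that $d(c,\id)<\varepsilon/4$.
Interpolating linearly in $r$ between $c$ and the identity, we write $c$ as a uniform limit of homeomorphisms $s_j^{-1}$, where each $s_j$ is the final map of a stratified isotopy in $U$.

By the induction hypothesis $B_2\cap\{r\ge\rho\}$ is squeezable.
Modify $(f_j)$ so that it matches over this set, and then apply Lemma \ref{lem:move} to $u_1,\dots,u_k$.
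With the constants chosen small enough, the new sequence, still denoted by $(f_j)$, has the following properties.
\begin{itemize}
\item It matches over $B_{5/4}\cap\{r\ge2\rho\}$ and matches $x$ over $B_{5/4}$.
\item It matches over $A^{\varepsilon/2}$ if the original sequence matched over $A^\varepsilon$.
\item We have $d(f_j,f')<\varepsilon/4$, and on $f'^{-1}(B_{5/4})$ we have $|xf_j|\le3/2$ and $|rf_j-rf'|<\rho$.
\end{itemize}

Finally let $E_j:=\hat s_j^{-1}\hat s_j'$, using lifts along $f_j$ and $f'$.
By \eqref{eq:pair} we can arrange that
\[\bigl(f_jE_j(z),\,f'(z)\bigr)\approx\bigl(cf_j(y),\,cf'(y)\bigr),\qquad y=\hat s_j'(z),\]
with errors less than $\varepsilon/10$ and tending to $0$.
Hence $d(f_jE_j,f')<\varepsilon$, and the matching over $A$ is preserved.
Suppose $f'(z)\in B_1$.
For large $j$ we have $f'(y)\in B_{5/4}$.
If $rf'(y)\ge2\rho$, then $d(f_j(y),f'(y))$ is small.
Otherwise $c$ sends both $f_j(y)$ and $f'(y)$ to the spine, and their $x$-coordinates are close.
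Both estimates are uniform, so $(f_jE_j)$ matches over $B_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:glu}]
For $A\subset Y$, let $d_A(f,f')$ be the uniform distance on $f^{-1}(A)\cup f'^{-1}(A)$.
Let $C'\subset\Int C''$, where $C'$ and $C''$ are compact subsets of $U$, and let $\varepsilon'>0$.
We claim that there is $\delta'>0$ such that if $d_{C''}(f,f')<\delta'$, then for any $\eta>0$ there is a homeomorphism $H$ of $W$ with
\begin{equation}\label{eq:it}
d(fH,f)<\varepsilon',\qquad d_{C'}(fH,f')<\eta.
\end{equation}

Take $\varepsilon''<\varepsilon'/2$ such that the closed $\varepsilon''$-neighborhood of $C'$ lies in $\Int C''$.
Apply Lemma \ref{lem:sq} to this neighborhood, to $\varepsilon''$, and to the constant sequence $f$, with $U$ replaced by $\Int C''$ and $W$ by $W_0:=f^{-1}(C'')\cup f'^{-1}(C'')$.
Let $\delta'<\varepsilon''$ be the resulting constant.
The homeomorphisms $H_j$ are compactly supported in $f^{-1}(\Int C'')\cup f'^{-1}(\Int C'')$, so they extend to $W$ by the identity.
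If $fH_j(z)\in C'$, then $z\in W_0$, and so $f'(z)$ lies in the $\varepsilon''$-neighborhood of $C'$.
Therefore \eqref{eq:it} holds for $H=H_j$ with $j$ large.

Now choose compact neighborhoods $C_i\subset U$ of $C$ with $C_{i+1}\subset\Int C_i$ for $i\ge0$.
Let $\delta_i$ be the constant of the claim for $C_{i+1}$, $C_i$, and $\varepsilon'=2^{-i-2}\varepsilon$.
We may assume $\delta_i\to0$.
Put $\delta:=\delta_0$.
Starting with $f_0:=f$ and applying \eqref{eq:it} with $\eta=\delta_{i+1}$, we obtain maps $f_i=fH_i$ such that
\[d(f_{i+1},f_i)<2^{-i-2}\varepsilon,\qquad d_{C_i}(f_i,f')<\delta_i.\]
They converge uniformly to a map $f''$ with $d(f'',f)<\varepsilon$ and $f''=f'$ on $f'^{-1}(C)$.
\end{proof}

\end{document}
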